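\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}\newcommand{\Prob}{\mathbb P}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}\newcommand{\cB}{\mathcal B}
\newcommand{\cU}{\mathcal U}\newcommand{\bB}{\mathbf B}
\newcommand{\op}{\mathrm{op}}\newcommand{\dd}{\,\mathrm d}
\newcommand{\dBL}{d_{\mathrm{BL}}}\newcommand{\one}{\mathbf 1}
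\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\cond}{\operatorname{cond}}
\newcommand{\hX}{\widehat X}\newcommand{\hY}{\widehat Y}
\newcommand{\hPhi}{\widehat\Phi}
\newcommand{\head}[1]{\par\smallskip\noindent\textbf{#1}\ }

\title[Concentration for eigenvalues of matrix polynomials]{Concentration at speed $n^2$ for the eigenvalues of polynomials in random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $P$ be a noncommutative polynomial with matrix coefficients, not necessarily self-adjoint, and let $X$ be a tuple of independent $n\times n$ GUE matrices. Write $\mu_{P(X)}$ for the empirical eigenvalue distribution of $P(X)$, and $\mu_{P(x)}$ for the Brown measure of the same polynomial in free semicircular variables. For each $\varepsilon>0$ we show that
\[
 \Prob\{\dBL(\mu_{P(X)},\mu_{P(x)})>\varepsilon\}\le e^{-cn^2}
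\]
for large $n$. The speed $n^2$ is optimal. The best earlier bound for general $P$ was $O(n^{-A})$ for every $A$. Our estimate also holds for complex Wigner and iid matrices whose subgaussian entries have a bounded, $L^1$-H\"older density, and for Gaussian perturbations of deterministic matrices. The proof uses no least singular value bound. It estimates a negative moment of the characteristic polynomial at order $n$ points simultaneously, by integrating over the similarity orbit of a linear pencil.
\end{abstract}
\maketitle

\section{Introduction and main results}

Let $X=(X_1,\dots,X_k)$ be random Hermitian matrices of size $n$, and let $P$ be a fixed polynomial in $k$ noncommuting variables. For a square matrix $M$, let $\mu_M$ be the uniform measure on its eigenvalues, counted with algebraic multiplicity. If the $X_i$ are independent Wigner matrices and $P$ is self-adjoint, the global behavior of $\mu_{P(X)}$ is classical. Asymptotic freeness \cite{Voi,Dyk} identifies its limit. Concentration of measure \cite{GZ} shows, for Gaussian or bounded entries, that a fixed deviation from this limit has probability at most $e^{-cn^2}$.

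Neither argument applies when $P(X)$ is not normal. Its eigenvalues are not controlled by its limiting $*$-moments, and they are not Lipschitz functions of the entries. The first difficulty has recently been overcome: $\mu_{P(X)}$ converges to the Brown measure of the free limit \cite{CGH,HanGin,CKMYZ,HanWig}. This paper deals with the second. We prove that concentration at speed $n^2$ holds for every polynomial, just as in the self-adjoint case. In particular, opening a macroscopic hole in the limiting spectrum costs $e^{-cn^2}$, and the limit law survives any change of measure of relative entropy $o(n^2)$.

\subsection{Relation to earlier work}

\head{Concentration and large deviations of spectral measures.}
Guionnet and Zeitouni \cite{GZ} proved the basic concentration inequalities for Hermitian matrices, and Meckes and Szarek \cite{MS} treated traces of noncommutative polynomials. For Ginibre matrices the explicit eigenvalue density gives a large deviation principle at speed $n^2$ \cite{BZ,PH}. It also gives the concentration inequality of Chafa\"i, Hardy and Ma\"ida \cite[Corollary 1.11]{CHM}, who point out that they do not know how to derive it from the Gaussian law of the entries. For iid subgaussian entries with bounded density, Han \cite[Theorem 1.3]{HanLD} proved that the spectral radius is below a fixed $r<1$ with probability at most $e^{-cn^2}$.

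\head{Convergence to the Brown measure.}
\'Sniady \cite{Sni} showed that a small Ginibre perturbation forces convergence to the Brown measure. Convergence for unperturbed polynomials was conjectured in \cite{BSS}. For Ginibre polynomials without adjoints it was proved by Cook, Guionnet and Husson \cite{CGH} in degree two and by Han \cite{HanGin} in all degrees. Collins, Kitagawa, Miyagawa, Yuan and Zhong \cite{CKMYZ} proved it for all scalar polynomials in GUE matrices. Their Theorem 1.1(c) bounds the probability of a fixed deviation by $O(n^{-A})$ for every $A$, which is the strongest earlier estimate we know for general $P$. Han \cite{HanWig} proved convergence in probability for real and complex Wigner and iid matrices with bounded densities. Each of these four papers uses a least singular value estimate.

\subsection{Common setting}

Let $\cH_n$ be the real vector space of $n\times n$ Hermitian matrices. An unmarked norm of a matrix or tuple is the Hilbert--Schmidt norm. The letter $G$ denotes a tuple of independent GUE matrices, independent of everything else, normalized so that $\sqrt n\,G$ is a standard Gaussian vector in $\cH_n^k$. Constants $C,c>0$ do not depend on $n$ and can differ between occurrences.

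Fix a $q\times q$ matrix $P$ of noncommutative polynomials in $k$ variables. Let $x=(x_1,\dots,x_k)$ be bounded self-adjoint elements of a tracial von Neumann algebra $(\mathcal M,\tau)$. The Brown measure \cite{Bro} of $P(x)$ is the probability measure $\mu_{P(x)}$ with logarithmic potential
\[
 U_{P(x)}(z)=\int\log|z-w|\dd\mu_{P(x)}(w)
 =\tfrac1q(\Tr\otimes\tau)\log|z-P(x)|.
\]
For matrices, $U_{P(X)}(z)=(qn)^{-1}\log|\det(z-P(X))|$. We write $\dBL$ for the bounded Lipschitz distance and $\rho$ for the spectral radius.

A law on $\R^j$ is \emph{regular} if it has a density $\psi$ such that, for some $M<\infty$ and $0<\gamma\le1$,
\begin{equation}\label{eq:regular}
 \psi\le M,\qquad \int e^{|y|^2/M}\psi(y)\dd y\le2,\qquad
 \int|\psi(y+h)-\psi(y)|\dd y\le M|h|^\gamma\quad(h\in\R^j).
\end{equation}
Every bounded subgaussian density of bounded variation is regular. Examples are nondegenerate Gaussian laws and the uniform law on a disk or a square.

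\subsection{Quadratic concentration}

\begin{theorem}[Wigner and iid inputs]\label{thm:wigner}
Let $X_1,\dots,X_k$ be independent Wigner matrices. Suppose that the entries of $\sqrt nX_i$ above the diagonal have a fixed centered, variance-one, regular law on $\C$, and that the diagonal entries have a fixed centered regular law on $\R$. Let $x$ be a standard free semicircular family. For every $P$, every $\varepsilon>0$ and every compact $\mathcal C\subset\C$, there are $c>0$ and $n_0$ such that
\begin{equation}\label{eq:main}
 \Prob\Bigl\{\dBL(\mu_{P(X)},\mu_{P(x)})
 +\|U_{P(X)}-U_{P(x)}\|_{L^1(\mathcal C)}>\varepsilon\Bigr\}
 \le e^{-cn^2},\qquad n\ge n_0.
\end{equation}
The same bound holds, with a free circular limit, for $*$-polynomials in independent matrices $n^{-1/2}(\xi_{ab})$ whose entries are iid with a centered, variance-one, regular law on $\C$.
\end{theorem}

Independence of the entries enters only through the three properties in the next theorem.

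\begin{theorem}[General inputs]\label{thm:general}
For each $n$ let $X$ be a random element of $\cH_n^k$. Assume the following.
\begin{enumerate}
\item[(A1)] There are $C_0,\beta,\theta>0$ such that, for all $n$, all $0<s<1$ and all Borel sets $\mathcal F$,
\[
 \Prob\{X\in\mathcal F\}\le e^{C_0s^\beta n^2}\,\Prob\{X+sG\in\mathcal F\}^\theta.
\]
\item[(A2)] For each $r>0$ there is $c_r>0$ such that, for large $n$, every convex $1$-Lipschitz function $F$ on $\cH_n^k$ satisfies
$\Prob\{|F(X)-F(X')|>r\sqrt n\}\le e^{-c_rn^2}$. Here $X'$ is an independent copy of $X$.
\item[(A3)] There is a bounded self-adjoint tuple $x$ such that $n^{-1}\Tr w(X)\to\tau(w(x))$ in probability for every word $w$.
\end{enumerate}
Then \eqref{eq:main} holds for every $P$, $\varepsilon$ and $\mathcal C$.
\end{theorem}

\subsection{Holes, optimality and changes of measure}

\begin{corollary}[Holes and optimality of the speed]\label{cor:holes}
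In the setting of Theorem~\ref{thm:wigner}, let $P$ be scalar and nonconstant, and let $O\subset\C$ be an open set meeting $\spec P(x)$. For large $n$,
\begin{equation}\label{eq:hole}
 \Prob\{\spec P(X)\cap O=\varnothing\}\le e^{-cn^2}.
\end{equation}
In particular, $\Prob\{\rho(P(X))\le r\}\le e^{-c_rn^2}$ for each $r<\rho(P(x))$ and large $n$.

For GUE inputs, the probability in \eqref{eq:hole} is at least $e^{-Cn^2}$ if $P(0)\notin\overline O$, and the probability in \eqref{eq:main} is at least $e^{-Cn^2}$ for all sufficiently small $\varepsilon$.
\end{corollary}

\begin{proof}
The measure $\mu_{P(x)}$ has no atoms and its support is $\spec P(x)$; see \cite[Theorem 1.3 and the discussion after it]{CKMYZ}. Hence $\mu_{P(x)}(O)>0$, and \eqref{eq:hole} follows from \eqref{eq:main}.

For $0<\delta<1$, scaling the Gaussian density gives, for large $n$,
\[
 \Prob\{\max_i\|G_i\|_\op\le3\delta\}
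 \ge\delta^{kn^2}\Prob\{\max_i\|G_i\|_\op\le3\}\ge\tfrac12\delta^{kn^2}.
\]
On this event all eigenvalues of $P(G)$ are within $C\delta$ of $P(0)$. Since $\mu_{P(x)}$ is not a point mass, a small fixed $\delta$ gives both lower bounds.
\end{proof}

\begin{corollary}[Stability under subquadratic entropy]\label{cor:entropy}
Let $\Prob_n$ be the law of a tuple satisfying \textup{(A1)--(A3)}, and let $\mathbb Q_n$ have relative entropy $H(\mathbb Q_n\mid\Prob_n)=o(n^2)$. Then $\mu_{P(X)}\to\mu_{P(x)}$ weakly in $\mathbb Q_n$-probability.
\end{corollary}

\begin{proof}
Apply $\mathbb Q_n(\mathcal F)\log(1/\Prob_n(\mathcal F))\le H(\mathbb Q_n\mid\Prob_n)+\log2$ to the event in \eqref{eq:main}.
\end{proof}

\subsection{Examples and scope}

\head{Independent components.}
The following lemma, proved in Subsection~\ref{sec:entries}, allows arbitrary means, variance profiles bounded above and below, and correlations between transposed entries.

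\begin{lemma}[Verification of the hypotheses]\label{lem:entries}
Let $Y\in\cH_n^k$ be deterministic, and write $\cH_n^k$ as an orthogonal sum of real subspaces of dimension at most four. Suppose that the corresponding components of $\sqrt n(X-Y)$ are independent and satisfy \eqref{eq:regular} with constants independent of the component and of $n$. Then \textup{(A1)} and \textup{(A2)} hold.
\end{lemma}

Theorem~\ref{thm:wigner} follows from this lemma and Theorem~\ref{thm:general}. Indeed, an iid matrix can be written as $(X_1+\mathrm iX_2)/\sqrt2$ with $X_1,X_2$ Hermitian, and (A3) is asymptotic freeness \cite{Voi,Dyk}, \cite[Section 5.4]{AGZ}. The same reasoning covers $X=Y+tG$ for any fixed $t>0$, whenever the deterministic tuples $Y$ are bounded in operator norm and converge in distribution.

\head{Dependent entries.}
Let $X$ have density $e^{-\Psi}$ with $cnI\preceq\nabla^2\Psi\preceq CnI$. By Jensen's inequality, the density of $X+sG$ is at least $e^{-\Psi-Cks^2n^2/2}$, which gives (A1). Concentration for uniformly log-concave measures gives (A2). Thus Theorem~\ref{thm:general} applies whenever (A3) holds.

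\begin{remark}[What is not proved]
We do not identify a rate function. We also do not treat discrete or real entries, so Theorem~\ref{thm:wigner} does not contain the full statements of \cite[Theorem 1.3]{HanLD} or \cite{HanWig}. The real case has a specific obstruction. For real symmetric inputs, $[X_1,X_2][X_3,X_4]$ is a product of two antisymmetric matrices, so its nonzero eigenvalues have even multiplicity. The negative moment used below is then too singular.
\end{remark}

\subsection{The proof mechanism}

Regularized log-determinants concentrate at speed $n^2$, so the task is to remove the regularization. This cannot be done at one point $z$: moving a single eigenvalue exponentially close to $z$ may cost only $e^{-O(n)}$. We therefore estimate a negative moment of a product of determinants at $m$ points, with $m$ proportional to $n$. A negative moment of this kind is used in the border estimate of \cite{HanLD}, where the expectation is over one row and one column of an iid matrix.

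We first replace $z-P$ by its irreducible linear factors, as in \cite{HKV,HanGin,CKMYZ}. The direct sum of one factor over the $m$ points is a pencil with coefficient tuple $\bB$ of size $p\asymp m$. Its inverse squared determinant is a Gaussian integral over $n\times p$ matrices, a standard representation \cite{Fyo}. We write the integration variable as $Vg$, with $V$ well conditioned and $g\in GL_p(\C)$. This replaces $\bB$ by $g\bB g^{-1}$.

For fixed $V$, the integrand depends only on the products $X_iV$. Noise of rank $O(p)$ therefore suffices to regularize it, at a cost that is a small multiple of $np$ in the exponent. Two further losses occur, one from the constraint that $V^*X_iV$ is Hermitian and one from the integral over $g$. Both are of order $p^2$, which is small compared with $np$. The second loss is controlled by the Jacobian of the Schur decomposition, as in \cite{Gin}, applied to the \emph{coefficients} of the pencil.

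\subsection{Organization}
Section~\ref{sec:reduction} deduces Theorem~\ref{thm:general} from a factorization and a smoothed estimate. Section~\ref{sec:smoothed} derives the smoothed estimate from the negative moment bound, which is proved in Section~\ref{sec:moment}. Section~\ref{sec:deferred} proves the factorization and Lemma~\ref{lem:entries}.

\section{Reduction to irreducible pencils}\label{sec:reduction}

\subsection{External inputs and common estimates}

Theorem~\ref{thm:general} uses three classical results.
\begin{itemize}
\item Burnside's theorem: over an algebraically closed field, an irreducible unital algebra of $d\times d$ matrices is the full matrix algebra.
\item The Fuglede--Kadison determinant is multiplicative. For a block triangular operator, with the unnormalized matrix trace, it is the product of the determinants of the diagonal blocks \cite{Bro}.
\item A sequence of subharmonic functions on $\C$ that is locally uniformly bounded above either tends to $-\infty$ locally uniformly or has a subsequence converging in $L^1_{\rm loc}$ \cite[Theorem 4.1.9]{Hor}.
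\end{itemize}

For a linear map $M$ with singular values $\sigma_j$, put
\[
 \cN(M)=\sum_j\log^+\sigma_j=\log\max_{j\ge0}\|{\textstyle\bigwedge^j}M\|_\op.
\]
This quantity is additive over direct sums. For maps between spaces of dimension at most $N$,
\begin{equation}\label{eq:N}
 \cN(MM')\le\cN(M)+\cN(M'),\qquad
 \cN(M+M')\le\cN(M)+\cN(M')+N\log2.
\end{equation}
The second inequality follows from the first and $M+M'=(I\ \ I)(M\oplus M')(I\ \ I)^T$. If $M$ is block triangular with possibly rectangular diagonal blocks $M_j$, Gram--Schmidt orthogonalization of the columns gives
\begin{equation}\label{eq:gram}
 \det M^*M\ge\prod_j\det M_j^*M_j.
\end{equation}

For an operator $L$ on $\C^{n\times d}$ and $\eta\ge0$, define
\[
 \Phi_\eta(L)=\frac1n\log\det(LL^*+\eta^2).
\]

\begin{lemma}[Regularized determinants]\label{lem:Phi}
Let $\eta>0$.
\begin{enumerate}
\item[(i)] $\Phi_\eta(L)$ is increasing in $\eta$ and convex in $\log\eta$.
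\item[(ii)] $L\mapsto\Phi_\eta(L)$ is a difference of two convex functions, each $\eta^{-1}\sqrt{d/n}$-Lipschitz.
\item[(iii)] $\Phi_\eta(SLS^{-1})\ge\Phi_{\eta/\cond S}(L)$, where $\cond S=\|S\|_\op\|S^{-1}\|_\op$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) holds for each summand $\log(\sigma_j^2+\eta^2)$. For (ii) we use the splitting in \cite[Lemma 2.2]{HanLD}. The derivative of $\sigma\mapsto\log(\sigma^2+\eta^2)$ increases from $0$ to $1/\eta$ and then decreases to $0$. This function is therefore a difference of two convex, nondecreasing, $1/\eta$-Lipschitz functions on $[0,\infty)$. The sum of such a function over the singular values is convex in $L$, and Mirsky's inequality gives the Lipschitz constant. For (iii),
\[
 \det(SMM^*S^*+\eta^2)=|\det S|^2\det\bigl(MM^*+\eta^2(S^*S)^{-1}\bigr)
 \ge|\det S|^2\det\bigl(MM^*+\eta^2\|S\|_\op^{-2}\bigr).
\]
Apply this with $M=LS^{-1}$, and then to the adjoint to remove $S^{-1}$.
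\end{proof}

\subsection{The factorization and the smoothed estimate}

\begin{definition}[Admissible families]\label{def:adm}
Let $\cD\subset\C$ be a closed disk. A tuple $B(z)=(B_1(z),\dots,B_k(z))$ of $d\times d$ matrices, holomorphic near $\cD$, is \emph{admissible} if there are $d^2$ words and a noncommutative polynomial $f$ with the following properties.
\begin{enumerate}
\item[(B1)] For each $z\in\cD$, these words evaluated at $B(z)$ form a basis of $M_d(\C)$.
\item[(B2)] $f(B(z))=\operatorname{diag}(\lambda_1(z),\dots,\lambda_d(z))$. The functions $\lambda_u$ are nonconstant, and their values are distinct at each $z\in\cD$.
\item[(B3)] For all $z,z'\in\cD$, the matrices $f(B(z))$ and $f(B_1(z')^*,\dots,B_k(z')^*)$ have no common eigenvalue.
\end{enumerate}
\end{definition}

For such a family, define an operator on $\C^{n\times d}$ and its log-determinants by
\[
 L(z;X)V=V-\sum_{i=1}^kX_iVB_i(z),\qquad \Phi_\eta(z;X)=\Phi_\eta(L(z;X)).
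\]
In tensor notation, $L(z;X)=I-\sum_iB_i(z)^T\otimes X_i$. This formula also defines $L(z;x)$, and we put $\Phi_\eta(z;x)=(\Tr\otimes\tau)\log(L(z;x)L(z;x)^*+\eta^2)$. Angle brackets denote the average over $z\in\cD$ with respect to area.

\begin{proposition}[Local factorization]\label{prop:factor}
Almost every point of $\C$ is the center of a closed disk $\cD$, disjoint from $\spec P(0)$, that carries finitely many admissible families $B^\alpha$ satisfying
\begin{equation}\label{eq:factor}
 q\,U_{P(y)}(z)=\log|\det(z-P(0))|+\frac12\sum_\alpha\Phi^\alpha_0(z;y),\qquad z\in\cD.
\end{equation}
Here $y$ is either $x$ or any element of $\cH_n^k$, and the sum may be empty.
\end{proposition}

From now on $\zeta=e^{-2n}$. The main estimate says that, on average over $z$, the singular values below $\eta^2$ contribute no more than a constant times the change in regularization from $\eta$ to $\eta^2$, up to a small error.

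\begin{proposition}[Smoothed estimate]\label{prop:smoothed}
Fix an admissible family, $K\ge1$ and $a\ge3$. There are $\Lambda,\eta_0>0$ with the following property. For $0<\eta<\eta_0$, let $\cB_\eta$ be the set of $X\in\cH_n^k$ such that $\|X\|\le K\sqrt n$ and
\[
 \bigl\langle\Phi_{\eta^2}(\cdot;X)-\Phi_\zeta(\cdot;X)\bigr\rangle
 >\Lambda\bigl\langle\Phi_\eta(\cdot;X)-\Phi_{\eta^2}(\cdot;X)\bigr\rangle+\sqrt\eta.
\]
Then, for $n\ge n_0(\eta)$,
\[
 \sup_{Y\in\cH_n^k}\Prob\{Y+\eta^aG\in\cB_\eta\}\le e^{-\eta^2n^2}.
\]
\end{proposition}

The exponent $\eta^2$ does not depend on $a$. This allows us to take the noise so small that (A1) removes it.

\subsection{Proof of the concentration theorem}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Call an event \emph{negligible} if its probability is at most $e^{-cn^2}$ for some $c>0$ and all large $n$.

\head{Regularized quantities.}
Suppose that $F_n$ is a difference of two convex $C/\sqrt n$-Lipschitz functions and that $F_n(X)$ converges in probability to a constant $F_\infty$. For fixed $r>0$ and large $n$,
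\[
 \Prob\{|F_n(X)-F_\infty|>2r\}\le2\,\Prob\{|F_n(X)-F_n(X')|>r\},
\]
so the event on the left is negligible by (A2). Taking $F_n(X)=\|X\|/\sqrt n$, we find $K\ge1$ such that $\{\|X\|>K\sqrt n\}$ is negligible.

Now fix a disk and one of its families in Proposition~\ref{prop:factor}. By (A3), the moments of $LL^*$ converge, so $\Phi_\eta(z;X)\to\Phi_\eta(z;x)$ in probability for each $z$ and each $\eta>0$. Lemma~\ref{lem:Phi}(ii) lets us apply the preceding observation. It also shows that $\Phi_\eta(z;X)$ is $C/\eta$-Lipschitz in $z$ when $\|X\|\le K\sqrt n$. A finite net therefore gives, outside a negligible event,
\begin{equation}\label{eq:regconc}
 \sup_{z\in\cD}|\Phi_{\eta'}(z;X)-\Phi_{\eta'}(z;x)|\le\eta,
 \qquad\eta'\in\{\eta,\eta^2\}.
\end{equation}
Each $\Phi_0^\alpha(\cdot;x)$ is bounded above on $\cD$, and their sum is integrable by \eqref{eq:factor}. Hence each is integrable, and monotone convergence gives
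\[
 \omega(\eta):=\langle\Phi_\eta(\cdot;x)-\Phi_0(\cdot;x)\rangle\longrightarrow0
 \qquad(\eta\downarrow0).
\]

\head{Removing the regularization.}
Take $a=\max\{3,3/\beta\}$. By (A1) and Proposition~\ref{prop:smoothed}, applied conditionally on $X$,
\[
 \Prob\{X\in\cB_\eta\}\le\exp\{(C_0\eta^3-\theta\eta^2)n^2\}.
\]
This event is negligible for small $\eta$. Moreover, for large $n$ and all $z,X$,
\[
 1\wedge(\Phi_{\eta^2}-\Phi_0)\le\Phi_{\eta^2}-\Phi_\zeta+de^{-2n}.
\]
Indeed, if all singular values of $L$ are at least $e^{-n}$, then $\Phi_\zeta-\Phi_0\le de^{-2n}$. Otherwise $\Phi_{\eta^2}-\Phi_\zeta\ge n^{-1}\log(\eta^4e^{2n}/2)\ge1$. Together with \eqref{eq:regconc}, this shows that outside a negligible event
\[
 \bigl\langle1\wedge|\Phi_0(\cdot;X)-\Phi_0(\cdot;x)|\bigr\rangle
 \le(\Lambda+1)(\omega(\eta)+2\eta)+\sqrt\eta+de^{-2n}.
\]
The right side is arbitrarily small when $\eta$ is small and $n$ is large.

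Choose countably many disks $\cD_l$ from Proposition~\ref{prop:factor} that cover almost all of $\C$. Let $e_l(X)$ be the average of $1\wedge|U_{P(X)}-U_{P(x)}|$ over $\cD_l$. Summing over the families in \eqref{eq:factor}, we conclude that $\{e_l(X)>r\}$ is negligible for every $l$ and every $r>0$.

\head{From potentials to measures.}
It remains to find $l_0$ such that no deterministic tuple, of any size, with $\|X\|\le K\sqrt n$ and $\max_{l\le l_0}e_l(X)\le1/l_0$ belongs to the event in \eqref{eq:main}. Suppose there is no such $l_0$. We then obtain a sequence of tuples in that event whose potentials converge to $U_{P(x)}$ locally in measure. Since $\cN(X_i)\le\|X_i\|^2\le K^2n$, \eqref{eq:N} gives
\[
 U_{P(X)}(z)\le(qn)^{-1}\cN(z-P(X))\le C(1+\log^+|z|).
\]
By compactness for subharmonic functions, a subsequence converges in $L^1_{\rm loc}$, necessarily to $U_{P(x)}$. Taking Laplacians, $\mu_{P(X)}\to\mu_{P(x)}$ as distributions along this subsequence. All these measures have mass one, so the convergence is weak. This is a contradiction.
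\end{proof}

\section{The smoothed estimate}\label{sec:smoothed}

Fix an admissible family. We state the negative moment bound for a pencil with one additional variable $X_0$, whose coefficient is scalar. We then remove $X_0$ by a congruence.

\subsection{Negative moments at many points}

Let $0<s\le1/2$. For $\hX=(X_0,X_1,\dots,X_k)\in\cH_n^{k+1}$, put
\[
 \widehat L(z;\hX)V=V-sX_0V-\sum_{i=1}^kX_iVB_i(z),\qquad
 \hPhi_\eta(z;\hX)=\Phi_\eta(\widehat L(z;\hX)).
\]
For $\mathbf z=(z_1,\dots,z_m)\in\cD^m$, let $\Delta(\mathbf z)$ be the Vandermonde determinant of the $dm$ numbers $\lambda_u(z_j)$. Given a center $\hY\in\cH_n^{k+1}$, write
\[
 \cG_r=\{\hX:\|\hX-\hY\|\le rs\sqrt n\}.
\]

\begin{proposition}[Negative moment bound]\label{prop:moment}
Let $K,r\ge1$. There are $b,C\ge1$, depending only on $K$, $r$ and the family, such that the following holds. Suppose that $n\ge C$, $\log n\le m\le n/C$, $0<s\le1/2$ and $\|\hY\|\le K\sqrt n$. Let $\hX=\hY+s(G_0,\dots,G_k)$ with independent GUE matrices $G_i$. For every $\mathbf z\in\cD^m$,
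\begin{equation}\label{eq:moment}
 |\Delta(\mathbf z)|^2\,\E\Bigl[\one_{\cG_r}(\hX)\,e^{-n\sum_j\hPhi_\zeta(z_j;\hX)}\Bigr]
 \le e^{Cs^2nm}s^{-Cm^2}\sup_{\hX'\in\cG_{r+1}}e^{-n\sum_j\hPhi_{s^b}(z_j;\hX')}.
\end{equation}
\end{proposition}

We will twice use the following identity. If $\phi(X)$ is proportional to $\exp(-n\|X-Y\|^2/2s^2)$, the parallelogram law gives
\begin{equation}\label{eq:mid}
 \phi(X)=e^{n\|H\|^2/2s^2}\sqrt{\phi(X+H)\,\phi(X-H)}\qquad\text{for all }X,H.
\end{equation}

\subsection{Proof of the smoothed estimate}

\begin{proof}[Proof of Proposition~\ref{prop:smoothed}]
Put $s=\eta^a$ and $m=\lceil\eta n\rceil$. Throughout, $\eta$ is small and $n$ is large in terms of $\eta$. Constants may depend on $a$, $K$ and the family, but not on $\eta$ or $Y$.

Choose $r_0\ge1$ with $\Prob\{\|G\|>r_0\sqrt n\}\le e^{-n^2}$, and let
\[
 \cB'=\cB_\eta\cap\{X:\|X-Y\|\le r_0s\sqrt n\}.
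\]
We may assume that $\cB'$ is nonempty, so that $\|Y\|\le(K+1)\sqrt n$. We apply Proposition~\ref{prop:moment} with $\hY=(0,Y)$, norm bound $K+1$ and $r=r_0+4$. With the resulting exponent $b$, set
\[
 \Lambda=ab,\qquad \Theta=\Phi_{\eta^2}-\Lambda(\Phi_\eta-\Phi_{\eta^2}),
\]
and define $\widehat\Theta$ from $\hPhi$ in the same way.

\head{An exponential moment for the average over $z$.}
Since $s^b=\eta^{\Lambda}$, Lemma~\ref{lem:Phi}(i) gives $\hPhi_{s^b}\ge\widehat\Theta$. For $\hX\in\cG_{r+1}$ we have $\|\widehat L(z;\hX)-L(z;Y)\|\le Cs\sqrt n$. Hence Lemma~\ref{lem:Phi}(ii) gives
\begin{equation}\label{eq:Theta}
 |\widehat\Theta(z;\hX)-\Theta(z;Y)|\le Cs\eta^{-2}\le C\eta.
\end{equation}
Thus \eqref{eq:moment} implies
\[
 \E\Bigl[\one_{\cG_r}(\hX)\,|\Delta(\mathbf z)|^2\,
 e^{n\sum_j(\Theta(z_j;Y)-\hPhi_\zeta(z_j;\hX))}\Bigr]\le e^{C\eta\log(1/\eta)nm}.
\]
Let $z_1,\dots,z_m$ be independent and uniform on $\cD$. By (B2), the differences $\lambda_u(z)-\lambda_v(z)$, $u\ne v$, are bounded away from zero. Each $\lambda_u(z)-\lambda_v(z')$ is a nonzero holomorphic function near $\cD^2$, so the logarithm of its modulus is integrable. Therefore $\E_{\mathbf z}\log|\Delta(\mathbf z)|\ge-Cm^2$. Jensen's inequality in $\mathbf z$, with $\hX$ fixed, now gives
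\[
 \E\Bigl[\one_{\cG_r}(\hX)\,e^{nm\langle\Theta(\cdot;Y)-\hPhi_\zeta(\cdot;\hX)\rangle}\Bigr]
 \le e^{C\eta\log(1/\eta)nm}.
\]
By Markov's inequality, the set
\[
 \widehat\cB=\bigl\{\hX\in\cG_r:\langle\Theta(\cdot;Y)-\hPhi_\zeta(\cdot;\hX)\rangle\ge\tfrac34\sqrt\eta\bigr\}
\]
satisfies
\begin{equation}\label{eq:Bhat}
 \Prob\{(sG_0,Y+sG)\in\widehat\cB\}\le e^{-\eta^{3/2}n^2/2}.
\end{equation}

\head{Removing the additional variable.}
Fix $G_0$ with $\|G_0\|_\op\le3$, and put $R=(I-s^2G_0)^{1/2}$. The linear map $\mathcal EX=RXR-X$ on $\cH_n^k$ has operator norm at most $3s^2$. Let $X\in\cB'$ and $\hX=(sG_0,RXR)$. Then $\hX\in\cG_r$, and
\[
 \widehat L(z;\hX)V=R\,L(z;X)(RV).
\]
The singular values of $\widehat L$ are thus at most $1+3s^2$ times those of $L$, so $\hPhi_\zeta(z;\hX)\le\Phi_\zeta(z;X)+6ds^2$. Also $|\Theta(z;X)-\Theta(z;Y)|\le C\eta$, by \eqref{eq:Theta} at the point $(0,X)$. The definition of $\cB_\eta$ says that $\langle\Theta(\cdot;X)-\Phi_\zeta(\cdot;X)\rangle>\sqrt\eta$. Hence $\hX\in\widehat\cB$.

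Let $\phi$ be the density of $Y+sG$. Use \eqref{eq:mid} with $H=\mathcal EX$, which has norm at most $3Ks^2\sqrt n$ on $\cB'$. Cauchy--Schwarz and $|\det(I\pm\mathcal E)|^{-1}\le e^{Cs^2n^2}$ give
\begin{align*}
 \Prob\{Y+sG\in\cB'\}^2
 &\le e^{Cs^2n^2}\int_{\cB'}\phi(X+\mathcal EX)\dd X\int_{\cH_n^k}\phi(X-\mathcal EX)\dd X\\
 &\le e^{Cs^2n^2}\,\Prob\{(sG_0,Y+sG)\in\widehat\cB\mid G_0\}.
\end{align*}
Average over the event $\|G_0\|_\op\le3$, which has probability at least $1/2$, and use \eqref{eq:Bhat}. We obtain
\[
 \Prob\{Y+sG\in\cB_\eta\}\le e^{-n^2}+\sqrt2\,e^{Cs^2n^2-\eta^{3/2}n^2/4}\le e^{-\eta^2n^2}.\qedhere
\]
\end{proof}

\section{The negative moment bound}\label{sec:moment}

We state three lemmas, deduce Proposition~\ref{prop:moment}, and then prove the lemmas. In this section constants depend only on $K$, $r$ and the family. We may assume that $\Delta(\mathbf z)\ne0$.

\subsection{Three estimates on the similarity orbit}

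Put $p=dm$. Define a tuple $\bB$ of $p\times p$ matrices by
\[
 \bB_0=sI_p,\qquad \bB_i=\bigoplus_{j=1}^mB_i(z_j)\quad(1\le i\le k).
\]
For any tuple $T=(T_0,\dots,T_k)$ of square matrices, set
\begin{gather*}
 L_TV=V-\sum_{i=0}^kX_iVT_i,\qquad \Sigma_T=\sum_{i=0}^kT_i^*T_i,\\
 \ell(T)=\log\det(I+\Sigma_T),\qquad E(T)=\det(L_TL_T^*+s^8\Sigma_T).
\end{gather*}
In $E(T)$ the matrix $\Sigma_T$ acts by right multiplication. We write $L_T(\hX)$ when the argument matters. Note that $\cN(T_i)\le\ell(T)$ and $L_\bB=\bigoplus_j\widehat L(z_j;\hX)$. With $T^g=(gT_ig^{-1})_i$,
\begin{equation}\label{eq:sim}
 L_T(Vg)=(L_{T^g}V)g.
\end{equation}

\begin{lemma}[Determinants along the orbit]\label{lem:det}
There is $b\ge1$ such that the following holds. For $\hX\in\cG_{r+1}$ put $D=\exp\bigl(n\sum_j\hPhi_{s^b}(z_j;\hX)\bigr)$. For all $g\in GL_p(\C)$,
\[
 E(\bB^g)\ge s^{Cnp}e^{n\ell(\bB^g)},\qquad E(\bB^g)\ge D,\qquad D\le e^{Cnp}.
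\]
\end{lemma}

Let $\cU\subset\C^{n\times p}$ be the set of matrices with all $p$ singular values in $[1/2,2]$. For $V\in\cU$, let $\Pi_V$ be the real orthogonal projection of $\C^{n\times p}$ onto $\{W:V^*W\text{ is Hermitian}\}$. Let $N_0,\dots,N_k$ be independent $n\times p$ matrices with iid standard complex Gaussian entries.

\begin{lemma}[Cost of the Hermitian constraint]\label{lem:herm}
Let $V\in\cU$ and $T=\bB^g$. Then $\sum_i(\Pi_VN_i)T_i$ has a density, which is everywhere at most
\[
 J(T):=s^{-p^2}e^{Cp(p+\ell(T))}
\]
times the density of $\sum_iN_iT_i$.
\end{lemma}

Fix a Haar measure $\mathrm dg$ on $GL_p(\C)$. Let $\kappa$ be the measure of the set of matrices with singular values in $[1/2,2]$. Let $\mathcal K$ be the set of matrices with singular values in $[e^{-4n},e^{4n}]$.

\begin{lemma}[Volume of the orbit]\label{lem:vol}
There is a constant $C_1$ such that
\[
 |\Delta(\mathbf z)|^2\,\kappa^{-1}\int_{\mathcal K}e^{-C_1p\,\ell(\bB^g)}\dd g\le e^{Cp^2}.
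\]
\end{lemma}

\subsection{Proof of the negative moment bound}

\begin{proof}[Proof of Proposition~\ref{prop:moment}]
For a positive definite $p\times p$ matrix $\Gamma$, let
\[
 \gamma_\Gamma(W)=\pi^{-np}(\det\Gamma)^{-n}\exp(-\Tr W\Gamma^{-1}W^*).
\]
This is the density of $N_0\Gamma^{1/2}$. It satisfies $\gamma_\Gamma*\gamma_{\Gamma'}=\gamma_{\Gamma+\Gamma'}$, and $\sum_iN_iT_i$ has density $\gamma_{\Sigma_T}$.

\head{Gaussian representation.}
For $\hX\in\cG_r$,
\[
 e^{-n\sum_j\hPhi_\zeta(z_j;\hX)}=\det(L_\bB^*L_\bB+\zeta^2)^{-1}
 =\pi^{-np}\int_{\C^{n\times p}}e^{-\|L_\bB Z\|^2-\zeta^2\|Z\|^2}\dd Z.
\]
After normalization, the integrand is a Gaussian density whose covariance lies between $(Cn)^{-1}I$ and $e^{4n}I$. Under this law, $\|Z\|>e^{3n}$ has probability at most $npe^{-2n}$. If the least singular value of $Z$ is below $e^{-3n}$, some column is within $\sqrt p\,e^{-3n}$ of the span of the others. Since $Z$ has an independent iid Gaussian summand of variance $(Cn)^{-1}$, this has probability at most $Cnp^2e^{-6n}$. Thus at least half of the integral comes from matrices with singular values in $[e^{-3n},e^{3n}]$.

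For every $Z$ of rank $p$, polar decomposition and invariance of Haar measure give $\int\one_\cU(Zg^{-1})\dd g=\kappa$. Insert this identity and substitute $Z=Vg$, which has Jacobian $|\det g|^{2n}$. Our restriction on $Z$ forces $g\in\mathcal K$. By \eqref{eq:sim},
\begin{equation}\label{eq:rep}
 e^{-n\sum_j\hPhi_\zeta(z_j;\hX)}
 \le\frac2\kappa\int_{\mathcal K}\int_\cU\gamma_{(gg^*)^{-1}}\bigl(L_{\bB^g}(\hX)V\bigr)\dd V\dd g.
\end{equation}

\head{Adding noise of low rank.}
Fix $g$ and $V$, and write $T=\bB^g$ and $V^+=(V^*V)^{-1}V^*$. If $V^*W$ is Hermitian, then
\[
 \mathsf H(W)=WV^++(WV^+)^*-(V^+)^*V^*WV^+
\]
is Hermitian, $\mathsf H(W)V=W$, and $\|\mathsf H(W)\|\le6\|W\|$. Define $H\in\cH_n^{k+1}$ by $H_i=s^2n^{-1/2}\mathsf H(\Pi_VN_i)$. Its law is symmetric, and $\E\|H\|^2\le36(k+1)s^4p$.

The event $\|H\|^2\le72(k+1)s^4p$ has probability at least $1/2$. It implies $\|H\|\le s\sqrt n$, since $m\le n/C$. Let $\phi$ be the density of $\hX$. On this event apply \eqref{eq:mid}, and bound the geometric mean by the arithmetic mean. By symmetry of $H$,
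\begin{equation}\label{eq:addnoise}
 (\phi\one_{\cG_r})(\hX)\le2e^{Cs^2np}\,\E_H(\phi\one_{\cG_{r+1}})(\hX-H)
 \qquad\text{for every }\hX.
\end{equation}
Next,
\[
 L_T(\hX+H)V=L_T(\hX)V-s^2n^{-1/2}\sum_i(\Pi_VN_i)T_i.
\]
Lemma~\ref{lem:herm} therefore gives
\[
 \E_H\gamma_{(gg^*)^{-1}}\bigl(L_T(\hX+H)V\bigr)\le J(T)\,\gamma_\Gamma\bigl(L_T(\hX)V\bigr),
 \qquad\Gamma=(gg^*)^{-1}+\frac{s^4}n\Sigma_T.
\]
Combining this with \eqref{eq:addnoise} and translating $\hX$, we get
\begin{equation}\label{eq:smoothed}
 \E\bigl[\one_{\cG_r}\gamma_{(gg^*)^{-1}}(L_TV)\bigr]
 \le2e^{Cs^2np}J(T)\,\E\bigl[\one_{\cG_{r+1}}\gamma_\Gamma(L_TV)\bigr].
\end{equation}

\head{Integrating $V$.}
Neither $\Gamma$ nor $J(T)$ depends on $V$. Since $\|V\|^2\le4p$ on $\cU$,
\begin{equation}\label{eq:intV}
\begin{split}
 \int_\cU\gamma_\Gamma(L_TV)\dd V
 &\le e^{4s^4np}\int_{\C^{n\times p}}e^{-s^4n\|V\|^2}\gamma_\Gamma(L_TV)\dd V\\
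 &=e^{4s^4np}\det(L_TL_T^*+s^4n\Gamma)^{-1}\le e^{4s^4np}E(T)^{-1}.
\end{split}
\end{equation}

\head{Integrating $g$.}
Let $\alpha=C_2p/n$, where $C_2$ is the sum of $C_1$ and the constant in $J(T)$. The restriction $m\le n/C$ ensures $\alpha\le1$. On $\cG_{r+1}$, Lemma~\ref{lem:det} gives
\[
 E(T)^{-1}\le D^{-(1-\alpha)}\bigl(s^{Cnp}e^{n\ell(T)}\bigr)^{-\alpha}
 \le D^{-1}s^{-Cp^2}e^{-C_2p\ell(T)}.
\]
Here we used $s\le1/2$ to absorb $e^{Cp^2}$ into $s^{-Cp^2}$. Hence
\[
 J(T)E(T)^{-1}\le D^{-1}s^{-Cp^2}e^{-C_1p\ell(T)}.
\]
Multiply \eqref{eq:rep} by $\one_{\cG_r}$, take expectations, and apply \eqref{eq:smoothed}, \eqref{eq:intV} and the last bound. All integrands are nonnegative, so the order of integration is immaterial. The expectation in \eqref{eq:moment} is at most
\[
 e^{Cs^2np}s^{-Cp^2}\Bigl(\sup_{\cG_{r+1}}D^{-1}\Bigr)\,
 \kappa^{-1}\int_{\mathcal K}e^{-C_1p\ell(\bB^g)}\dd g.
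\]
Lemma~\ref{lem:vol} completes the proof.
\end{proof}

\subsection{Determinants along the orbit}

\begin{proof}[Proof of Lemma~\ref{lem:det}]
On $\cG_{r+1}$ we have $\|\hX\|^2\le Cn$. The arithmetic--geometric mean inequality gives $\hPhi_1(z;\hX)\le C$, and hence $D\le e^{Cnp}$ for any $b\ge1$.

\head{Growth in $\ell$.}
Let $T$ be any tuple of $p'\times p'$ matrices. Then $E(T)$ is the determinant of the Hermitian form
\[
 \mathsf q(W)=\|L_T^*W\|^2+s^8\sum_i\|WT_i^*\|^2.
\]
Put $\Omega=(I+s^{-8}\sum_iX_i^2)^{-1/2}$. The block row $\Omega(I,s^{-4}X_0,\dots,s^{-4}X_k)$ has operator norm one, and $W=L_T^*W+\sum_iX_iWT_i^*$. Therefore $\mathsf q(W)\ge\|\Omega W\|^2$. Since $\|\Omega\|_\op\le1$, also $\mathsf q(W)\ge s^8\|\Omega W\Sigma_T^{1/2}\|^2$. Thus
\[
 \mathsf q(W)\ge\tfrac12s^8\|\Omega W(I+\Sigma_T)^{1/2}\|^2.
\]
Take determinants and use $\det\Omega^{-2}\le(1+Cs^{-8})^n$. This gives
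\begin{equation}\label{eq:coercive}
 E(T)\ge s^{Cnp'}e^{n\ell(T)}.
\end{equation}

\head{Reduction to one point.}
Unitary conjugation of $T$ does not change $E(T)$. By the QR decomposition we may assume that $g$ is upper triangular, with $d\times d$ diagonal blocks $g_j$. Then $T=\bB^g$ is block upper triangular, with diagonal tuples $T^{(j)}=(sI_d,B(z_j))^{g_j}$. The map
\[
 W\longmapsto(L_T^*W,\ s^4WT_0^*,\dots,s^4WT_k^*)
\]
is block triangular when the columns are divided into $m$ groups of size $d$. By \eqref{eq:gram}, $E(T)\ge\prod_jE(T^{(j)})$. It suffices to prove $E(T^{(j)})\ge\exp(n\hPhi_{s^b}(z_j;\hX))$ for each $j$.

\head{One point.}
If $\ell(T^{(j)})\ge C_3\log(1/s)$ with $C_3$ large, then \eqref{eq:coercive} with $p'=d$ gives $E(T^{(j)})\ge\exp(n\hPhi_1(z_j;\hX))$, which is enough.

Otherwise $\|T_i^{(j)}\|_\op\le s^{-C_3}$ for all $i$. By (B1) and compactness of $\cD$, every $M\in M_d(\C)$ is a combination of the basis words in $B(z_j)$ with coefficients at most $C\|M\|_\op$. Hence $\|g_jMg_j^{-1}\|_\op\le s^{-C_4}\|M\|_\op$. Maximizing over matrices $M$ of rank one gives $\cond g_j\le s^{-C_4}$. Finally, $\Sigma_{T^{(j)}}\succeq s^2I$. By \eqref{eq:sim} and Lemma~\ref{lem:Phi}(iii),
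\[
 \frac1n\log E(T^{(j)})\ge\Phi_{s^5}(L_{T^{(j)}})\ge\hPhi_{s^{5+C_4}}(z_j;\hX).
\]
Take $b=5+C_4$.
\end{proof}

\subsection{The Hermitian constraint}

\begin{proof}[Proof of Lemma~\ref{lem:herm}]
For a real linear map $\mathcal A$, write $\operatorname{Jac}\mathcal A=(\det_\R\mathcal A\mathcal A^*)^{1/2}$. Let $\mathcal A(W_0,\dots,W_k)=\sum_iW_iT_i$, and let $\Pi_V$ act on each $W_i$. The two Gaussian vectors have real covariances $\frac12\mathcal A\Pi_V\mathcal A^*\preceq\frac12\mathcal A\mathcal A^*$. The ratio of their densities is therefore at most $\operatorname{Jac}\mathcal A/\operatorname{Jac}(\mathcal A\Pi_V)$, provided the denominator is positive.

Split each column into its components in $\operatorname{Ran}V$ and in the orthogonal complement. Both $\mathcal A$ and $\Pi_V$ respect this splitting, and $\Pi_V$ is the identity on the second part. Only the first part contributes to the ratio. Identify it with $M_p(\C)$ through the polar decomposition of $V$. There $\operatorname{Jac}\mathcal A=(\det\Sigma_T)^p\le e^{p\ell(T)}$, and the range of $\Pi_V$ is $|V|^{-1}\cH_p$, where $|V|=(V^*V)^{1/2}$. Since $|V|$ and its inverse have norm at most $2$, the denominator is at least $16^{-p^2}\operatorname{Jac}\mathcal A_{\rm h}$, where $\mathcal A_{\rm h}:\cH_p^{k+1}\to M_p(\C)$ is the restriction of $\mathcal A$.

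Write $M_p(\C)=\cH_p\oplus\mathrm i\cH_p$. Since $T_0=sI$, the variable $W_0$ contributes $sW_0$ to the first summand and nothing to the second. Applying \eqref{eq:gram} to $\mathcal A_{\rm h}^*$ gives
\[
 \operatorname{Jac}\mathcal A_{\rm h}\ge s^{p^2}\operatorname{Jac}\mathcal T,\qquad
 \mathcal T(W_1,\dots,W_k)=\frac1{2\mathrm i}\sum_{i=1}^k(W_iT_i-T_i^*W_i).
\]
The adjoint of $\mathcal T$ is the restriction to $\cH_p$ of $\mathcal S/2\mathrm i$, where
\[
 \mathcal S:M_p(\C)\to M_p(\C)^k,\qquad(\mathcal SW)_i=T_iW-WT_i^*.
\]
A real orthonormal basis of $\cH_p$ is a complex orthonormal basis of $M_p(\C)$. Hence $\operatorname{Jac}\mathcal T=2^{-p^2}(\det_\C\mathcal S^*\mathcal S)^{1/2}$.

To bound this determinant below, write $T^*=(T_i^*)_i$. For a word $w$, telescoping gives
\[
 w(T)W-Ww(T^*)=\sum_{w=w'iw''}w'(T)\,(\mathcal SW)_i\,w''(T^*),
\]
where the sum runs over the letters of $w$. Consequently, the map $\mathcal S_fW=f(T)W-Wf(T^*)$ factors as $\mathcal S_f=\mathcal R\mathcal S$. Here $\mathcal R$ is a fixed linear combination of products of coordinate projections and left or right multiplications by the $T_i$ and $T_i^*$. Each such multiplication on $M_p(\C)$ has $\cN\le p\ell(T)$. By \eqref{eq:N}, $\cN(\mathcal R)\le Cp(p+\ell(T))$. Taking $p^2$-th exterior powers,
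\[
 |\det\mathcal S_f|\le e^{Cp(p+\ell(T))}(\det\mathcal S^*\mathcal S)^{1/2}.
\]
The eigenvalues of $\mathcal S_f$ are the differences of the eigenvalues of $f(T)$ and $f(T^*)$. These matrices are similar to $f(\bB)$ and $f(\bB^*)$. By (B3) and compactness, $|\det\mathcal S_f|\ge c^{p^2}$. Combining the estimates proves the lemma.
\end{proof}

\subsection{The volume of the orbit}

\begin{proof}[Proof of Lemma~\ref{lem:vol}]
Use Iwasawa coordinates $g=u\nu h$, with $u$ unitary, $\nu$ unipotent upper triangular, and $h$ positive diagonal. The statement does not depend on the normalization of Haar measure, so we take
\[
 \mathrm dg=\mathrm du\dd\nu\prod_{j=1}^p\frac{\mathrm dh_j}{h_j}.
\]
Here $\mathrm du$ is Haar probability measure and $\mathrm d\nu$ is Lebesgue measure on the $N=p(p-1)/2$ complex entries above the diagonal.

\head{The normalizing constant.}
A strictly upper triangular matrix with iid complex Gaussian entries of variance $1/(Cp)$ has operator norm at most $1/2$ with probability at least $1/2$, if $C$ is large. Its density is at most $(Cp/\pi)^N$. Hence $\{\|\nu-I\|_\op\le1/2\}$ has volume at least $\frac12(\pi/Cp)^N$. Requiring also $1\le h_j\le4/3$ places all singular values of $g$ in $[1/2,2]$. Thus
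\begin{equation}\label{eq:kappa}
 \kappa\ge e^{-Cp^2}p^{-N}.
\end{equation}

\head{Schur coordinates.}
By (B2), $F=f(\bB)$ is diagonal. Therefore $f(\bB^g)=u(F+\Xi)u^*$, where $\Xi=\nu F\nu^{-1}-F$ is strictly upper triangular. From $(F+\Xi)\nu=\nu F$, the entry $\Xi_{jl}$ equals $(F_{ll}-F_{jj})\nu_{jl}$ plus a polynomial in entries of $\nu$ closer to the diagonal. So $\nu\mapsto\Xi$ is a bijection, and $\mathrm d\Xi=|\Delta(\mathbf z)|^2\dd\nu$. By \eqref{eq:N},
\[
 \log\det(I+\Xi\Xi^*)\le p\log2+2\cN(\Xi)\le C'(p+\ell(\bB^g)).
\]
Set $C_1=2C'$. On $\mathcal K$ the eigenvalues $h_j$ of $\nu h$ lie in $[e^{-4n},e^{4n}]$. It follows that
\begin{equation}\label{eq:orbit}
 |\Delta(\mathbf z)|^2\int_{\mathcal K}e^{-C_1p\ell(\bB^g)}\dd g
 \le(8n)^pe^{C_1p^2}\int\det(I+\Xi\Xi^*)^{-2p}\dd\Xi.
\end{equation}

\head{The triangular integral.}
For $1\le j<p$, let $c_j\in\C^j$ be the part of column $j+1$ of $\Xi$ above the diagonal. Define $M_1=1$ and $M_{j+1}=(M_j+c_jc_j^*)\oplus1$, so that $M_p=I+\Xi\Xi^*$. Substitute $c_j=M_j^{1/2}y_j$ successively. Then $\mathrm dc_j=\det M_j\dd y_j$ and $\det M_{j+1}=(1+|y_j|^2)\det M_j$. The last integral in \eqref{eq:orbit} becomes
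\[
 \prod_{j=1}^{p-1}\int_{\C^j}(1+|y|^2)^{-(p+1+j)}\dd y
 =\prod_{j=1}^{p-1}\frac{\pi^jp!}{(p+j)!}\le(\pi/p)^N.
\]
The factor $p^{-N}$ cancels against \eqref{eq:kappa}. Finally, $(8n)^p\le e^{Cp^2}$ because $p\ge\log n$.
\end{proof}

\section{The factorization and the entry estimates}\label{sec:deferred}

\subsection{Proof of the local factorization}

The reduction to irreducible monic pencils is standard \cite{HKV,HanGin}. Condition (B3) excludes intertwiners between a coefficient tuple and its adjoint. A no-intertwiner condition for holomorphic families, together with an alternative involving constant traces, also appears in the analysis of the Dyson equation in \cite{CKMYZ}.

\begin{proof}[Proof of Proposition~\ref{prop:factor}]
\emph{Linearization.} Apply the identity
\[
 \begin{pmatrix}u+vw&0\\0&1\end{pmatrix}
 =\begin{pmatrix}1&-v\\0&1\end{pmatrix}
  \begin{pmatrix}u&v\\-w&1\end{pmatrix}
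  \begin{pmatrix}1&0\\w&1\end{pmatrix}
\]
repeatedly to the terms of $z-P$ of degree at least two in the variables $y_1,\dots,y_k$. This yields
\[
 (z-P(y))\oplus I=\mathsf E(y)\Bigl(A_0(z)-\sum_iA_iy_i\Bigr)\mathsf F(y).
\]
Here $A_0$ is affine in $z$, the $A_i$ are constant matrices, and $\mathsf E,\mathsf F$ are products of unipotent triangular matrices. Setting $y=0$ shows that $\det A_0(z)=\det(z-P(0))$.

Let $\K$ be an algebraic closure of $\C(z)$. By a change of basis over $\K$, put the tuple $((A_0^{-1}A_i)^T)_i$ in block triangular form with irreducible diagonal blocks. Discard the zero blocks and call the others $B^\alpha$. For every tuple $Z$ of complex $t\times t$ matrices, Hermitian or not, we have in $\K$
\begin{equation}\label{eq:detK}
 \det(z-P(Z))=\det(z-P(0))^t\prod_\alpha\det\Bigl(I-\sum_i(B_i^\alpha)^T\otimes Z_i\Bigr).
\end{equation}

\emph{The polynomial $f$.} Fix a block $B=B^\alpha$, of size $d$. By Burnside's theorem, the words in $B$ span $M_d(\K)$. The nonempty words span a nonzero ideal, hence also all of $M_d(\K)$. Choose a basis $\mathcal W$ of nonempty words.

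We claim that for a nonempty word $w=i_1\cdots i_t$, the matrix $w(B)$ has no eigenvalue in $\C\setminus\{0\}$. Suppose that $\xi^{-t}$ is one, with $\xi\in\C$. Put $Z_i=\xi\sum_{j:i_j=i}e_{j+1}e_j^T$, with indices modulo $t$. For a matrix $V\in\K^{t\times d}$ with rows $v_j$, the equation $V=\sum_iZ_iVB_i$ reads $v_{j+1}=\xi v_jB_{i_j}$. It has a nonzero solution, with $v_1$ a left eigenvector of $w(B)$. The right side of \eqref{eq:detK} then vanishes, whereas the left side is a monic polynomial in $z$. This proves the claim.

For indeterminates $c=(c_w)_{w\in\mathcal W}$, consider
\[
 Q(\lambda,c)=\det\Bigl(\lambda-\sum_{w\in\mathcal W}c_ww(B)\Bigr)\in\K[\lambda,c].
\]
After a linear change of the variables $c$, this is the characteristic polynomial of a generic matrix. So it is irreducible, and its discriminant in $\lambda$ is nonzero. Extend $\partial_z$ to $\K$ and apply it to the coefficients of $Q$. Some basis word has nonzero trace. By the claim, it has an eigenvalue outside $\C$. Hence $Q\notin\C[\lambda,c]$, and $\partial_zQ\ne0$. Since $\partial_zQ$ has degree less than $d$ in $\lambda$, irreducibility shows that the resultant of $Q$ and $\partial_zQ$ in $\lambda$ is a nonzero element of $\K[c]$.

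As $\C$ is infinite, we can choose $c\in\C^{\mathcal W}$ at which neither the discriminant nor the resultant vanishes. Put $f=\sum_wc_ww$. The eigenvalues $\lambda_1,\dots,\lambda_d\in\K$ of $f(B)$ are distinct. None lies in $\C$, since a constant root of $Q(\cdot,c)$ would also be a root of $\partial_zQ(\cdot,c)$. Change basis in the block so that $f(B)$ is diagonal.

\emph{Choice of the disk.} Let $\widetilde f$ be obtained from $f$ by reversing the words and conjugating the coefficients. Let $\widetilde\lambda_v\in\K$ be the eigenvalues of $\widetilde f(B)$. Over all blocks, only finitely many algebraic functions of $z$ have appeared. The complement of a finite subset of $\C$ is covered by countably many open disks on which they have a common holomorphic branch. After enlarging the finite set, we may assume that $A_0(z)$ and all changes of basis are invertible there, and that (B1) and (B2) hold.

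On such a disk the eigenvalues of $f(B_1(z)^*,\dots,B_k(z)^*)=\widetilde f(B(z))^*$ are the conjugates of the $\widetilde\lambda_v(z)$. A nonconstant holomorphic function is not antiholomorphic. So each real analytic function $\lambda_u-\overline{\widetilde\lambda_v}$ is nonzero and vanishes only on a null set. Around any point outside these null sets, continuity gives a closed disk on which (B3) holds for every block.

Finally, substitute $y=x$ or $y\in\cH_n^k$ in the linearization. Multiplicativity and the triangular formula for the Fuglede--Kadison determinant give \eqref{eq:factor}.
\end{proof}

\subsection{Matrices with independent components}\label{sec:entries}

\begin{proof}[Proof of Lemma~\ref{lem:entries}]
There are at most $kn^2$ components. Constants depend only on $k$, $M$ and $\gamma$.

\emph{Proof of \textup{(A1)}.} Let a component $\xi$ have density $\psi$, and let $\psi_s$ be the density of $\xi$ plus $s$ times an independent standard Gaussian vector. Partition the space into cubes of side $s$. On each cube $Q$ we have $\psi_s\ge c\,\Prob\{\xi\in Q\}/|Q|$. Therefore, for $0<u<1$ and $R\ge1$,
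\[
 \Prob\{\psi_s(\xi)\le u\}\le CuR^4+\Prob\{|\xi|>R\}\le CuR^4+CR^{-4}.
\]
Taking $R=u^{-1/8}$ bounds this by $C\sqrt u$. Thus the ratio $\varrho=\psi(\xi)/\psi_s(\xi)$ satisfies $\E\varrho^{1/4}\le C$. By \eqref{eq:regular},
\[
 \E(1-\varrho^{-1})_+=\int(\psi-\psi_s)_+\le Cs^\gamma.
\]
Since $\varrho^{1/8}\le1+\varrho^{1/8}(1-\varrho^{-1})_+$, Cauchy--Schwarz gives $\E\varrho^{1/8}\le1+Cs^{\gamma/2}$. The likelihood ratio of $X$ with respect to $X+sG$ is the product of these independent ratios. H\"older's inequality now gives
\[
 \Prob\{X\in\mathcal F\}\le(1+Cs^{\gamma/2})^{8kn^2/9}\,\Prob\{X+sG\in\mathcal F\}^{1/9}.
\]

\emph{Proof of \textup{(A2)}.} We truncate as in \cite[Lemma 2.1]{HanLD}. Let $X^R$ be obtained by replacing each component $\xi$ by $\xi\one_{|\xi|\le R}$. By \eqref{eq:regular},
\[
 \E\exp\bigl(|\xi|^2\one_{|\xi|>R}/2M\bigr)\le1+2e^{-R^2/2M}.
\]
Chernoff's bound gives
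\[
 \Prob\{\|X-X^R\|>r\sqrt n/4\}\le\exp\Bigl(-\frac{r^2n^2}{32M}+2kn^2e^{-R^2/2M}\Bigr).
\]
Fix $R=R(r)$ so that the exponent is at most $-r^2n^2/64M$. The independent components of $X^R$ take values in sets of diameter at most $2R/\sqrt n$. Talagrand's convex distance inequality \cite[Theorem 4.1.1]{Tal} then gives, for every convex $1$-Lipschitz $F$,
\[
 \Prob\{|F(X^R)-\operatorname{Med}F(X^R)|>r\sqrt n/4\}\le4e^{-cr^2n^2/R^2}.
\]
Applying both bounds to $X$ and to $X'$ proves (A2).
\end{proof}

\begin{thebibliography}{CKM+26}

\bibitem[AGZ10]{AGZ} G. W. Anderson, A. Guionnet and O. Zeitouni, \emph{An introduction to random matrices}, Cambridge University Press, 2010.

\bibitem[BSS18]{BSS} S. T. Belinschi, P. \'Sniady and R. Speicher, \emph{Eigenvalues of non-Hermitian random matrices and Brown measure of non-normal operators: Hermitian reduction and linearization method}, Linear Algebra Appl. \textbf{537} (2018), 48--83.

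\bibitem[BZ98]{BZ} G. Ben Arous and O. Zeitouni, \emph{Large deviations from the circular law}, ESAIM Probab. Statist. \textbf{2} (1998), 123--134.

\bibitem[Bro86]{Bro} L. G. Brown, \emph{Lidskii's theorem in the type II case}, Geometric methods in operator algebras (Kyoto, 1983), Pitman Res. Notes Math. Ser. \textbf{123}, 1986, 1--35.

\bibitem[CHM18]{CHM} D. Chafa\"i, A. Hardy and M. Ma\"ida, \emph{Concentration for Coulomb gases and Coulomb transport inequalities}, J. Funct. Anal. \textbf{275} (2018), 1447--1483.

\bibitem[CKM+26]{CKMYZ} B. Collins, Y. Kitagawa, A. Miyagawa, W. Yuan and P. Zhong, \emph{Brown measures and spectral convergence for arbitrary GUE polynomials}, arXiv:2611.12785.

\bibitem[CGH22]{CGH} N. A. Cook, A. Guionnet and J. Husson, \emph{Spectrum and pseudospectrum for quadratic polynomials in Ginibre matrices}, Ann. Inst. Henri Poincar\'e Probab. Stat. \textbf{58} (2022), 2284--2320.

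\bibitem[Dyk93]{Dyk} K. Dykema, \emph{On certain free product factors via an extended matrix model}, J. Funct. Anal. \textbf{112} (1993), 31--60.

\bibitem[Fyo02]{Fyo} Y. V. Fyodorov, \emph{Negative moments of characteristic polynomials of random matrices: Ingham--Siegel integral as an alternative to Hubbard--Stratonovich transformation}, Nuclear Phys. B \textbf{621} (2002), 643--674.

\bibitem[Gin65]{Gin} J. Ginibre, \emph{Statistical ensembles of complex, quaternion, and real matrices}, J. Math. Phys. \textbf{6} (1965), 440--449.

\bibitem[GZ00]{GZ} A. Guionnet and O. Zeitouni, \emph{Concentration of the spectral measure for large matrices}, Electron. Comm. Probab. \textbf{5} (2000), 119--136.

\bibitem[Han26a]{HanGin} Y. Han, \emph{Brown measure convergence for the spectrum of polynomials in Ginibre matrices}, arXiv:2606.01664.

\bibitem[Han26b]{HanLD} Y. Han, \emph{Large deviations of the spectral radius of iid subgaussian random matrices}, arXiv:2610.05498.

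\bibitem[Han26c]{HanWig} Y. Han, \emph{Universality of Brown measure convergence for non-Gaussian matrix polynomials with adjoints}, arXiv:2611.20657.

\bibitem[HKV18]{HKV} J. W. Helton, I. Klep and J. Vol\v ci\v c, \emph{Geometry of free loci and factorization of noncommutative polynomials}, Adv. Math. \textbf{331} (2018), 589--626.

\bibitem[H\"or90]{Hor} L. H\"ormander, \emph{The analysis of linear partial differential operators I}, second ed., Springer, 1990.

\bibitem[MS12]{MS} M. W. Meckes and S. J. Szarek, \emph{Concentration for noncommutative polynomials in random matrices}, Proc. Amer. Math. Soc. \textbf{140} (2012), 1803--1813.

\bibitem[PH98]{PH} D. Petz and F. Hiai, \emph{Logarithmic energy as an entropy functional}, Contemp. Math. \textbf{217} (1998), 205--221.

\bibitem[\'Sni02]{Sni} P. \'Sniady, \emph{Random regularization of Brown spectral measure}, J. Funct. Anal. \textbf{193} (2002), 291--313.

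\bibitem[Tal95]{Tal} M. Talagrand, \emph{Concentration of measure and isoperimetric inequalities in product spaces}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{81} (1995), 73--205.

\bibitem[Voi91]{Voi} D. Voiculescu, \emph{Limit laws for random matrices and free products}, Invent. Math. \textbf{104} (1991), 201--220.

\end{thebibliography}
\end{document}
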